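\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title[Sharp multiplier theorems]{Sharp spectral multiplier theorems for degenerate elliptic operators of Grushin and contact type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We find the critical order of smoothness in the Mihlin--H\"ormander theorem for two classes of degenerate elliptic operators. For the Grushin operator $-\nabla_x\cdot(|x|^{2\alpha}\nabla_x)+|x|^{2\beta}\Delta_y$ on $\R^n\times\R^m$ it equals $\frac12(\frac n{1-\alpha}+m)$, in all dimensions and for every $\beta\ge0$. For an arbitrary sub-Laplacian on a compact contact manifold, or on any compact manifold with a fat distribution, it equals half the topological dimension. No symmetry of the metric is assumed. Both theorems include the weak type $(1,1)$ estimate and the corresponding Bochner--Riesz summability. In the opposite direction, we exhibit sub-Laplacians on compact surfaces whose critical order is arbitrarily large.
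\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\noindent
Two families of singular integrals come with a non-negative elliptic or subelliptic operator $L$: the Riesz transforms and the spectral multipliers $F(L)$. For the first family the basic question is the range of exponents. It is now known that $1<p\le2$ is admissible on every complete non-compact manifold \cite{CJLL}, and He \cite{He} has found the exact ranges for the power-degenerate operators of Robinson and Sikora \cite{RS}. For the second family the basic question is how many derivatives $F$ must have. We answer it for the operators of \cite{He}. The underlying idea then leads to the answer on all compact contact manifolds.

Let $n,m\ge1$, $0\le\alpha<1$ and $\beta\ge0$, and let $V$ be a measurable function on $\R^n$. Our first object is the Friedrichs operator on $L^2(\R^{n+m})$ given by
\begin{equation}\label{Grushin}
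L=-\nabla_x\cdot(|x|^{2\alpha}\nabla_x)+V(x)\Delta_y,
\qquad C_0^{-1}|x|^{2\beta}\le V(x)\le C_0|x|^{2\beta},
\end{equation}
with the sign convention $\Delta_y\ge0$. Its homogeneous dimension is
\[
\mathcal Q=\frac{n}{1-\alpha}+m+\frac{m\beta}{1-\alpha}.
\]

Fix a nonzero $\chi_0\in C_c^\infty(0,\infty)$. For $s>1/2$, the Mihlin--H\"ormander estimate of order $s$ is
\begin{equation}\tag{$\mathrm{MH}_s$}\label{MH}
\|F(L)\|_{L^1\to L^{1,\infty}}\le C\Bigl(|F(0)|+\sup_{t>0}\|\chi_0F(t\,\cdot)\|_{H^s(\R)}\Bigr).
\end{equation}
By interpolation and duality it gives the same bound on $L^p$ for $1<p<\infty$. For $\gamma\ge0$, the Bochner--Riesz estimate of order $\gamma$ is
\begin{equation}\tag{$\mathrm{BR}_\gamma$}\label{BR}
\sup_{t>0}\|(1-tL)_+^\gamma\|_{L^1\to L^1}<\infty .
\end{equation}

Gaussian heat kernel bounds yield a multiplier theorem of any order above $\mathcal Q/2$, with smoothness measured in $L^\infty$ \cite{DOS}. M\"uller and Stein \cite{MuS} and Hebisch \cite{Heb} discovered that on Heisenberg groups half the \emph{topological} dimension is enough. Martini, M\"uller and Nicolussi Golo \cite{MMN} proved that no smooth sub-Laplacian can do better. How far this phenomenon extends is a central problem of the subject.

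For \eqref{Grushin}, the sharp results known to us all have $\alpha=0$. The case $V=|x|^2$ was settled by Martini and Sikora \cite{MS} and Martini and M\"uller \cite{MM}. Chen and Sikora \cite{ChS} treated $V=\sum_j|x_j|$. Dall'Ara and Martini \cite{DM1} treated sums $\sum_jV_j(x_j)$ of regular functions comparable to $|x_j|^{2\beta}$. Their order is $\frac12\max\{n+m,(1+\beta)m\}$, which matches the lower bound only when $n\ge\beta m$. They also obtained the optimal order for a large class of $C^1$ coefficients when $n=m=1$ \cite{DM2}. Our first result needs no separation of variables, no regularity of $V$, and no relation between $n$, $m$ and $\beta$.

\begin{theorem}\label{thm1}
Let $L$ be given by \eqref{Grushin}, and put $D=\frac n{1-\alpha}+m$. Then \eqref{MH} holds for $s>D/2$, and \eqref{BR} holds for $\gamma>(D-1)/2$. If $V=|x|^{2\beta}$, they fail for $s<D/2$ and $\gamma<(D-1)/2$, respectively.
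\end{theorem}

Thus $\beta$ has no effect on the threshold, while $\alpha$ raises it. The proof uses no information on the eigenfunctions of the Schr\"odinger operators obtained by Fourier transform in $y$. These operators depend holomorphically on the coupling constant, and this confines the kernel in $y$. Averaging over the coupling constant then replaces pointwise eigenfunction bounds; see Part~\ref{part1}.

The confinement works because dilations in $y$ preserve the energy space, although they do not commute with $L$. Symmetries of this weak kind exist for operators with no invariance at all. Let $M$ be a compact connected manifold without boundary, with a smooth positive density. Let $X_j$ be finitely many smooth real vector fields, and set
\begin{equation}\label{subL}
L=\sum_jX_j^*X_j,\qquad |\nabla_Lu|^2=\sum_j|X_ju|^2.
\end{equation}
Suppose that the $X_j$ span a proper nonzero subbundle $\mathcal D\subset TM$. It is called \emph{fat} if, for each nonzero covector $\theta$ annihilating $\mathcal D_z$, the form $(X,Y)\mapsto\theta([X,Y])$ is non-degenerate on $\mathcal D_z$. Fat distributions of corank one are the contact distributions.

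\begin{theorem}\label{thm2}
Let $L$ be given by \eqref{subL}, with $\mathcal D$ fat, and put $D=\dim M$. Then \eqref{MH} holds for $s>D/2$, and \eqref{BR} holds for $\gamma>(D-1)/2$.
\end{theorem}

By \cite{MMN}, the number $D/2$ cannot be lowered. The theorem covers every smooth metric on $\mathcal D$. In particular, it covers the sub-Laplacian of every compact strictly pseudoconvex CR manifold and of every compact quaternionic contact manifold. The sharp order was known on homogeneous models, such as $\mathrm{SU}(2)$ \cite{CS}, complex and quaternionic spheres \cite{CKS,ACMM}, and M\'etivier groups \cite{MM2}. We know of no earlier sharp result for general contact metrics, even in dimension three.

The main step is to write every vector field as a pseudodifferential symmetry of $\mathcal D$ plus a horizontal operator. Consequently $F(\lambda^{-2}L)$ almost commutes with all vector fields, and it hardly moves high Euclidean frequencies; see Part~\ref{part2}.

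Some structural hypothesis is needed in both theorems. Our last result shows that the topological dimension alone gives no bound.

\begin{theorem}\label{thm3}
Let $k\ge3$ be an integer, and let $L$ be given by \eqref{subL} on a compact surface. Suppose that $L$ is elliptic away from one point $o$, and that in coordinates centred at $o$ the density is $dx\,dy$ and the nonzero vector fields are $\partial_x$, $x^k\partial_y$, $y\partial_y$. Then \eqref{MH} fails for every $s<k/2$.
\end{theorem}

Here $\mathcal Q=k+2$. The field $y\partial_y$ carries a wave of frequency $\lambda$ from the singular point to the elliptic region in a time of order $\log\lambda$. We do not find the exact threshold in this example, and we do not treat the endpoints in Theorems~\ref{thm1} and~\ref{thm2}.

Several tools are borrowed. The reduction to kernel estimates follows \cite{DMc,DOS}. Dyadic decomposition in the vertical frequency is used in \cite{MM}, and regularity of Schr\"odinger semigroups in the Fourier parameter was exploited by Hebisch \cite{Heb2} on solvable groups. Spectral averaging comes from the theory of random operators \cite{CH}. The symmetries in Part~\ref{part2} are a quantum version of guiding-centre coordinates (compare \cite{CHT}), and our use of iterated commutators is modelled on Beals' criterion \cite{Be}. The multiplier identities are those of Rellich and Morawetz.

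\medskip
\noindent\textbf{Outline.}
Section~\ref{sec2} reduces both positive results to an $L^1$ estimate on a ball. Part~\ref{part1} treats Grushin operators by holomorphic dependence and spectral averaging. Part~\ref{part2} treats fat distributions by commutators. Part~\ref{part3} proves Theorem~\ref{thm3}.

\section{Preliminaries}\label{sec2}

\subsection{Heat kernel bounds}
Let $L\ge0$ be self-adjoint on a metric measure space, and assume
\begin{gather}
|B(z,tr)|\le Ct^{\mathcal Q}|B(z,r)|,\qquad t\ge1,\tag{D}\label{D}\\
|e^{-tL}(z,z')|\le C|B(z',\sqrt t)|^{-1}e^{-cd(z,z')^2/t}.\tag{UE}\label{UE}
\end{gather}
We write $F(L)\delta_{z'}$ for the kernel of $F(L)$ with second variable $z'$. Estimates for it are understood for almost every $z'$.

If $F$ is smooth and supported in $[-4,4]$, Fourier inversion of $e^sF(s)$ gives
\begin{equation}\label{Fourier}
F(s)=\int_\R a(t)e^{-(1+it)s}\,dt,\qquad \int_\R|a(t)|(1+|t|)^l\,dt\le C_l\|F\|_{C^{l+1}} .
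\end{equation}
By \cite[Lemma~4.1]{DOS}, the $L^2$ norm of $(1+\lambda d(\cdot,z'))^le^{-(1+it)\lambda^{-2}L}\delta_{z'}$ is at most $C_l(1+|t|)^l|B(z',1/\lambda)|^{-1/2}$. Hence
\begin{equation}\label{W}
\bigl\|(1+\lambda d(\cdot,z'))^lF(\lambda^{-2}L)\delta_{z'}\bigr\|_2\le C_l|B(z',1/\lambda)|^{-1/2}\|F\|_{C^{l+1}} .
\end{equation}

\subsection{Reduction}
For $R\ge2$, an \emph{$R$-bump} is a smooth function $F$ supported in $[1/4,4]$ such that $\|F^{(j)}\|_2\le c_jR^j$ for all $j\ge0$. Constants may depend on the sequence $(c_j)$. Note that $\|F\|_{C^j}\le C_jR^{j+1}$.

\begin{proposition}\label{reduce}
Assume \eqref{D} and \eqref{UE}, and let $D\ge1$. Suppose that, for every $\eps>0$,
\begin{equation}\label{goal}
\int_{B(z',R/\lambda)}|F(\lambda^{-2}L)\delta_{z'}|\le C_\eps R^{D/2+\eps}
\end{equation}
uniformly in $z'$, $\lambda>0$, $R\ge2$ and the $R$-bump $F$. Then \eqref{MH} holds for $s>D/2$, and \eqref{BR} holds for $\gamma>(D-1)/2$.
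\end{proposition}

\begin{proof}
Let $K$ be the kernel in \eqref{goal} and let $0<\eps<1$. Since $F$ is also an $R^{1+\eps}$-bump, the hypothesis applies on $B(z',R^{1+\eps}/\lambda)$. By \eqref{W} and Cauchy--Schwarz, the integral of $(1+\lambda d)|K|$ outside this ball is at most $C_lR^{l+2}R^{-(1+\eps)(l-\mathcal Q-1)}$, which is bounded for large $l$. Thus $\int(1+\lambda d)^\eps|K|\le CR^{D/2+C\eps}$.

Let $F\in H^s$ be supported in $[1/2,2]$, where $s>D/2$. Multiplying its Littlewood--Paley pieces by a cutoff, we write $F=\|F\|_{H^s}\sum_{j\ge1}2^{-js}F_j$ with $2^j$-bumps $F_j$. For small $\eps$ it follows that
\begin{equation}\label{L1}
\int(1+\lambda d(\cdot,z'))^\eps|F(\lambda^{-2}L)\delta_{z'}|\le C\|F\|_{H^s}.
\end{equation}
On $[0,\infty)$, the function $(1-\cdot)_+^\gamma$ is the sum of a function covered by \eqref{W} and a function supported in $[1/2,2]$ which lies in $H^s$ for $s<\gamma+1/2$. This proves \eqref{BR}.

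By the Duong--McIntosh criterion \cite{DMc}, an $L^2$-bounded operator $T$ is of weak type $(1,1)$ if the kernel of $T(1-e^{-r^2L})$ has integral over $\{z:d(z,z')>r\}$, in absolute value, bounded uniformly in $r$ and $z'$. Take $T=F(L)$ and decompose $F$ dyadically. By \eqref{L1}, the piece at $\lambda^2=2^j$ contributes at most $\min\{1,\lambda^2r^2\}(1+\lambda r)^{-\eps}$ times the right-hand side of \eqref{MH}. These factors have a bounded sum.
\end{proof}

\subsection{A Rellich identity}
Let $L$ be as in \eqref{subL}, and let $w$, $g$ and the vector field $Z$ be real and smooth. Integration by parts gives
\begin{equation}\label{weight}
\langle Lw,gw\rangle=\int g|\nabla_Lw|^2+\frac12\int(Lg)w^2,
\end{equation}
and $\langle Lw,Zw\rangle=\sum_j\int X_jw\,[X_j,Z]w-\frac12\int(\dv Z)|\nabla_Lw|^2$. Since $Z+\frac12\dv Z$ is skew-symmetric, for every $E\in\R$ we obtain
\begin{equation}\label{Rellich}
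\bigl\langle(L-E)w,Zw+\tfrac12(\dv Z)w\bigr\rangle=\sum_j\int X_jw\,[X_j,Z]w+\frac14\int L(\dv Z)\,w^2 .
\end{equation}

\medskip
\noindent\textbf{Notation.}
A norm without subscript is an $L^2$ norm or an operator norm on $L^2$. We write $\|u\|_S$ for the norm in $L^2(S)$, and $A\simeq B$ when $cA\le B\le CA$.

\part{Multipliers of Grushin operators}\label{part1}

In this part $L$ is given by \eqref{Grushin}, and
\[
N=\frac n{1-\alpha},\qquad\sigma=\frac\beta{1-\alpha},\qquad\varrho(x)=\frac{|x|^{1-\alpha}}{1-\alpha}.
\]
Thus $D=N+m$ and $V\simeq\varrho^{2\sigma}$. Let $H=-\nabla\cdot(|x|^{2\alpha}\nabla)$ be the Friedrichs operator on $L^2(\R^n)$. Denote by $\nabla_H=|x|^\alpha\nabla$ its gradient, by $d_0$ its distance and by $B_0(x,r)$ its balls. Then $\varrho=d_0(\cdot,0)$, $dx=c\varrho^{N-1}d\varrho\,d\theta$, and
\begin{equation}\label{cone}
H=-\partial_\varrho^2-\frac{N-1}\varrho\partial_\varrho+\frac{\Delta_{\mathbb S^{n-1}}}{(1-\alpha)^2\varrho^2}.
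\end{equation}
By \cite{RS}, where measurable coefficients are allowed, $H$ and $L$ satisfy \eqref{D} and \eqref{UE}, and $H$ has unit propagation speed. Moreover,
\begin{equation}\label{vol}
|B_0(x,r)|\simeq r^n(r+\varrho(x))^{N-n},\quad |B((x,y),r)|\simeq|B_0(x,r)|\,r^m(r+\varrho(x))^{\sigma m}.
\end{equation}
The anisotropic dilations preserve the class \eqref{Grushin} with the same $C_0$. It therefore suffices to prove \eqref{goal} for $\lambda=1$ and $z'=(x',0)$. We put
\[
b=|B_0(x',1)|,\qquad Y=(1+\varrho(x'))^\sigma .
\]

\section{Kernel construction}

Let $F$ be smooth and supported in $[1/4,4]$. Choose a smooth $\chi$ supported in $[1/4,4]$ with $\sum_{\mu\in2^{\mathbb Z}}\chi(s/\mu^2)=1$ for $s>0$. The Fourier transform in $y$ gives $F(L)\delta_{z'}=\sum_\mu K_\mu$, where
\[
K_\mu(\cdot,y)=(2\pi)^{-m}\int_{\R^m}e^{iy\cdot\eta}\chi(|\eta|^2/\mu^2)\,F(H+|\eta|^2V)\delta_{x'}\,d\eta .
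\]
For fixed $\mu$, set
\begin{gather*}
W=\mu^2V,\qquad H_\rho=H+\rho W,\\
\omega=1+d_0(x,x')+\mu|y|,\qquad\|K\|_*=(b\mu^{-m})^{1/2}\|K\|.
\end{gather*}
For $\operatorname{Re}\rho>0$, the forms of the $H_\rho$ are a holomorphic family of closed sectorial forms of half-angle $|\arg\rho|$. The Feynman--Kac formula gives
\begin{equation}\label{dom}
|e^{-tH_\rho}(x,x')|\le e^{-tH}(x,x'),\qquad t>0.
\end{equation}
By Plancherel's theorem,
\begin{equation}\label{Planch}
\|K_\mu\|_*^2\le C\int_{1/4}^4\|F(H_\rho)\delta_{x'}\|^2\,b\,d\rho .
\end{equation}

\begin{lemma}\label{confine}
For every integer $l\ge0$, we have $\|\omega^lK_\mu\|_*\le C_l\|F\|_{C^{l+1}}$.
\end{lemma}

\begin{proof}
By \eqref{dom}, estimate \eqref{W} holds for $H_\rho$ uniformly in $\rho>0$. This deals with the weight $(1+d_0)^l$.

Let $t\in\R$. If $|\arg\rho|\le c/(1+|t|)$, then $e^{-(1/2+it)H_\rho}$ is a contraction depending holomorphically on $\rho$. By \eqref{dom}, $\|e^{-H_\rho/2}\delta_{x'}\|\le Cb^{-1/2}$. Cauchy's inequalities therefore give
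\[
\|\partial_\rho^je^{-(1+it)H_\rho}\delta_{x'}\|\le C_j(1+|t|)^jb^{-1/2},\qquad\rho\in[1/4,4].
\]
By \eqref{Fourier}, $\|\partial_\rho^jF(H_\rho)\delta_{x'}\|\le C_jb^{-1/2}\|F\|_{C^{j+1}}$. Multiplication by $\mu y$ corresponds to $i\mu\nabla_\eta$, and $\rho=|\eta|^2/\mu^2$. Plancherel's theorem now deals with the weight $(\mu|y|)^l$.
\end{proof}

\begin{lemma}\label{high}
There is $\kappa>0$ such that $\|K_\mu\|_*\le C(1+\mu Y)^{-\kappa}\|F\|_\infty$.
\end{lemma}

\begin{proof}
Let $h=e^{-H_\rho}\delta_{x'}$ with $\rho\in[1/4,4]$, so that $\|F(H_\rho)\delta_{x'}\|\le C\|F\|_\infty\|h\|$. We have $\|h\|^2\le C/b$ and $\int Wh^2\le4\|H_\rho^{1/2}h\|^2\le C/b$. For $0<\eps\le1/2$, let $S=\{\varrho<\eps(1+\varrho(x'))\}$. Outside $S$ we have $W\ge c\eps^{2\sigma}(\mu Y)^2$. On $S$ we have $d_0(\cdot,x')\ge(\varrho(x')-1)/2$. Since $b\ge c$, the Gaussian bound gives $\|h\|_S^2\le C\eps^N/b$. Hence
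\[
b\|h\|^2\le C\bigl(\eps^N+\eps^{-2\sigma}(\mu Y)^{-2}\bigr).
\]
For $\mu Y\ge1$, take $2\eps$ to be a small negative power of $\mu Y$ and use \eqref{Planch}.
\end{proof}

\section{Averaging over the coupling constant}

The following estimate allows the smoothness of $F$ to be measured in $L^2$.

\begin{proposition}\label{average}
Uniformly in $\mu$ and $x'$, we have $\|K_\mu\|_*\le C\|F\|_2$.
\end{proposition}

Spectral averaging only sees the part of space where $W$ is not too small. We therefore first control solutions of $(H-a)u=f$ by their values there. Throughout this section $a\in[1/4,4]$, $u\in\mathcal D(H)$ and $f=(H-a)u$.

\begin{lemma}\label{free}
For $x_0\in\R^n$ and $r\ge1$,
\[
\|u\|_{B_0(x_0,1)}\le C\bigl(r^{-1/2}\|u\|_{B_0(x_0,2r)}+r^{1/2}\|f\|_{B_0(x_0,2r)}\bigr).
\]
\end{lemma}

\begin{proof}
Spherical harmonics and Hankel transforms diagonalize \eqref{cone}, and give
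\[
\|G(\sqrt H)\delta_x\|^2=c\int_0^\infty|G(\tau)|^2\varrho(x)^{2-N}\sum_\ell d_\ell J_{\nu_\ell}(\tau\varrho(x))^2\,\tau\,d\tau .
\]
For $n\ge2$, the multiplicities satisfy $d_\ell\le C(1+\ell)^{n-2}$, and
\[
\nu_\ell=\bigl((N/2-1)^2+(1-\alpha)^{-2}\ell(\ell+n-2)\bigr)^{1/2}.
\]
For $n=1$ there are two terms, of orders $N/2-1$ and $|N/2-1|$. They correspond to the even and odd Friedrichs conditions described in \cite[Section~2.1]{He}.

We claim that $\sum_\ell d_\ell J_{\nu_\ell}(t)^2\le Ct^{N-2}(1+t)^{n-N}$. The bound $|J_\nu(t)|\le(t/2)^\nu/\Gamma(\nu+1)$ settles the case $t\le1$, and also the terms with $\nu_\ell>4t$. For $n=1$ and $t\ge1$, use $J_\nu(t)^2\le C_\nu/t$. For $n\ge2$ and $t\ge1$, it remains to show that $\sum_\ell J_{\nu_\ell}(t)^2\le C$. Schl\"afli's formula gives
\[
J_\nu(t)=\frac1{2\pi}\int_{-\pi}^\pi e^{i(t\sin\theta-\nu\theta)}\,d\theta+O\Bigl(\frac1{t+\nu}\Bigr).
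\]
As a function of $\nu$, the integral is bounded in $H^1(\R)$ uniformly in $t$. Each unit interval contains boundedly many $\nu_\ell$, so the claim follows.

By the claim and \eqref{vol}, $\|G(\sqrt H)\delta_x\|^2\le C|B_0(x,1)|^{-1}\|G\|_2^2$ if $G$ is supported in $[1/4,4]$. For a general bounded $G$ we deduce
\begin{equation}\label{density}
\|\mathbf1_{B_0(x_0,1)}G(\sqrt H)\|\le C\|G\|_{[1/4,4]}+\sup_{\tau\ge0,\ \tau\notin[1/4,4]}|G(\tau)|.
\end{equation}
Choose an even Schwartz function $\phi\ge0$ with $\phi(0)=1$ and $\operatorname{supp}\hat\phi\subset[-1,1]$. Put
\[
\Phi(\tau)=\frac{\phi(r(\tau-\sqrt a))+\phi(r(\tau+\sqrt a))}{1+\phi(2r\sqrt a)},\qquad\Psi(\tau)=\frac{1-\Phi(\tau)}{\tau^2-a}.
\]
Both functions are even and entire of exponential type $r$, and $u=\Phi(\sqrt H)u+\Psi(\sqrt H)f$. By finite propagation, the two terms on $B_0(x_0,1)$ depend only on $u$ and $f$ in $B_0(x_0,2r)$. For $\tau\ge0$, both $|\Phi|$ and $|\Psi|/r$ are at most $C(1+r|\tau-\sqrt a|)^{-1}$. Now apply \eqref{density}.
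\end{proof}

\begin{lemma}\label{shell}
For every $r>0$,
\[
\|u\|_{\{\varrho\le r\}}\le C\bigl(\|u\|_{\{r\le\varrho\le4r\}}+r\|f\|_{\{\varrho\le4r\}}\bigr).
\]
\end{lemma}

\begin{proof}
Let $v=\theta(\varrho/r)u$, where $\theta$ is smooth, equals $1$ on $[0,2]$ and vanishes on $[3,\infty)$. Put $g=(H-a)v$. Caccioppoli's inequality gives
\[
\|g\|\le C\|f\|_{\{\varrho\le4r\}}+C(r^{-1}+r^{-2})\|u\|_{\{r\le\varrho\le4r\}}.
\]
So it suffices to prove $\|v\|\le C\min\{r,r^2\}\|g\|$.

Let $v_s$ be the unitary dilation of $v$ by the factor $s$ in the variable $\varrho$. Its generator $A=\varrho\partial_\varrho+N/2$ is skew-adjoint. Hence $\frac N2\|v\|\le\|\varrho\partial_\varrho v\|\le3r\|\nabla_Hv\|$ and $\|Av\|\le6r\|\nabla_Hv\|$. By homogeneity,
\[
(s^2-1)\|\nabla_Hv\|^2=\operatorname{Re}\langle Hv_s+Hv,v_s-v\rangle .
\]
Dividing by $s-1$ and letting $s\to1$, we get $\|\nabla_Hv\|^2=\operatorname{Re}\langle g,Av\rangle$. Thus $\|\nabla_Hv\|\le6r\|g\|$ and $\|v\|\le Cr^2\|g\|$. Finally, $a\|v\|^2\le\|\nabla_Hv\|^2+\|g\|\|v\|$ gives $\|v\|\le C(1+r)\|g\|$.
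\end{proof}

\begin{lemma}\label{observe}
For all $x_0$ and $\mu$ there is $\vartheta_0>0$ such that, for $0<\vartheta\le\vartheta_0$,
\[
\|u\|_{B_0(x_0,1)}\le C\bigl(\|W^{1/2}u\|+\|(W+\vartheta)^{-1/2}f\|\bigr).
\]
The constant $C$ is independent of $x_0$, $\mu$ and $\vartheta$. The same estimate holds with $\min\{W,k\}$ in place of $W$, for every $k\ge1$.
\end{lemma}

\begin{proof}
Write $\varrho_0=\varrho(x_0)$, and recall that $W\simeq\mu^2\varrho^{2\sigma}$.

\textit{Case 1: $\mu^2(1+\varrho_0)^{2\sigma}\le1$.} Choose $r\ge1$ with $r\mu^2(r+\varrho_0)^{2\sigma}=1$, and let $\vartheta_0=1/r$. If $\varrho_0\ge4r$, then $W\simeq1/r$ on $B_0(x_0,2r)$, and Lemma~\ref{free} gives the result. Otherwise $B_0(x_0,2r)\subset\{\varrho\le6r\}$. We then have $W\simeq1/r$ on $\{6r\le\varrho\le24r\}$ and $W\le C/r$ on $\{\varrho\le24r\}$. Combine Lemma~\ref{free} with Lemma~\ref{shell} at radius $6r$.

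\textit{Case 2: $\mu^2(1+\varrho_0)^{2\sigma}>1$.} Let $\vartheta_0=1$. If $\varrho_0\ge2$ or $\sigma=0$, then $W\ge c$ on $B_0(x_0,1)$. Otherwise $r=\mu^{-1/\sigma}<3$. We have $W\ge c$ on $\{\varrho\ge r\}$ and $W\le C$ on $\{\varrho\le4r\}$, so Lemma~\ref{shell} applies.

All the bounds on $W$ used here survive truncation at a level $k\ge1$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{average}]
We first show that, for $h$ supported in a ball $B_0(x_0,1)$,
\begin{equation}\label{avh}
\int_{1/4}^4\|F(H_\rho)h\|^2\,d\rho\le C\|F\|_2^2\|h\|^2 .
\end{equation}
By monotone convergence of forms and Fatou's lemma, we may replace $W$ by $\min\{W,k\}$. Let $I=[a-\vartheta,a+\vartheta]$ with $\vartheta\le\vartheta_0$, and put $E_\rho=\mathbf1_I(H_\rho)$.

We recall the spectral averaging inequality \cite{CH}:
\begin{equation}\label{SA}
\int_{1/4}^4\|E_\rho W^{1/2}\psi\|^2\,d\rho\le C\vartheta\|\psi\|^2 .
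\end{equation}
To prove it, let $v_\rho=(H_\rho-a-i\vartheta)^{-1}W^{1/2}\psi$ and $q(\rho)=\langle v_\rho,W^{1/2}\psi\rangle$. The function $q$ is bounded and holomorphic for $\operatorname{Im}\rho\le0$. Taking imaginary parts in the equation for $v_{-i}$ gives $\|W^{1/2}v_{-i}\|^2\le|q(-i)|$, whence $|q(-i)|\le\|\psi\|^2$. For real $\rho$ we have $\|E_\rho W^{1/2}\psi\|^2\le2\vartheta\operatorname{Im}q(\rho)$. So \eqref{SA} follows from the Poisson formula for $\operatorname{Im}q(-i)$.

By Lemma~\ref{observe} and the Hahn--Banach theorem, there are $\psi,g\in L^2$ with $\|\psi\|+\|(W+\vartheta)^{1/2}g\|\le C\|h\|$ such that, for all $u\in\mathcal D(H)$,
\begin{align*}
\langle u,h\rangle&=\langle W^{1/2}u,\psi\rangle+\langle(H-a)u,g\rangle\\
&=\langle W^{1/2}u,\psi-\rho W^{1/2}g\rangle+\langle(H_\rho-a)u,g\rangle .
\end{align*}
Taking $u=E_\rho h$, we obtain
\[
\|E_\rho h\|\le\|E_\rho W^{1/2}\psi\|+4\|E_\rho W^{1/2}(W^{1/2}g)\|+\vartheta\|g\|.
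\]
Hence \eqref{SA} gives $\int_{1/4}^4\|E_\rho h\|^2d\rho\le C\vartheta\|h\|^2$. Covering $[1/4,4]$ by such intervals and letting $\vartheta\to0$ proves \eqref{avh}.

Now write $F(H_\rho)\delta_{x'}=F_1(H_\rho)h_\rho$, where $F_1(s)=e^sF(s)$ and $h_\rho=e^{-H_\rho}\delta_{x'}$. We have $h_\rho=(2\pi i)^{-1}\oint h_\zeta(\zeta-\rho)^{-1}d\zeta$, over a fixed circle around $[1/4,4]$ in the right half-plane. Partition $\R^n$ into sets $S_j$ contained in the unit balls centred at a maximal $1$-separated set. By \eqref{dom}, \eqref{UE} and \eqref{D}, $\sum_j\|h_\zeta\|_{S_j}\le Cb^{-1/2}$ uniformly in $\zeta$. Apply \eqref{avh} to each $h_\zeta\mathbf1_{S_j}$, and conclude by Minkowski's inequality and \eqref{Planch}.
\end{proof}

\section{Proof of Theorem~\ref{thm1}}

\subsection{The kernel estimate}
Let $F$ be an $R$-bump and let $s>D/2$. By \eqref{vol}, $\int\omega^{-2s}\le Cb\mu^{-m}$. For $l\ge2s$, H\"older's inequality gives
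\[
\|K_\mu\|_1\le C\|\omega^sK_\mu\|_*\le C\|K_\mu\|_*^{1-s/l}\|\omega^lK_\mu\|_*^{s/l}.
\]
Insert Lemmas~\ref{confine} and~\ref{high} and Proposition~\ref{average}. With $s$ close to $D/2$ and $l$ large, we find
\[
\|K_\mu\|_1\le C_\eps R^{D/2+\eps}\min\{1,R(\mu Y)^{-\kappa}\}^{1/2}.
\]
For small $\mu$ we use $|B(z',R)|\le CR^{\mathcal Q}bY^m$, which yields
\[
\int_{B(z',R)}|K_\mu|\le CR^{\mathcal Q/2}(\mu Y)^{m/2}.
\]
Only $O(\log R)$ dyadic values satisfy $R^{-\mathcal Q}\le\mu Y\le R^{1/\kappa}$, and the other terms form geometric series. This proves \eqref{goal}, and Proposition~\ref{reduce} gives the positive assertions.

\subsection{Sharpness}
Let $V=|x|^{2\beta}$ and $z=1+i/R$, with $R$ large. If \eqref{MH} holds, then
\begin{equation}\label{res1}
\|(L-z)^{-1}\|_{p\to p}\le C_pR^{s+1/2},\qquad1<p<2.
\end{equation}
If \eqref{BR} holds, the identity $(\xi-z)^{-1}=(\gamma+1)\int_0^\infty(t-\xi)_+^\gamma(t-z)^{-\gamma-2}dt$ gives
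\begin{equation}\label{res2}
\|(L-z)^{-1}\|_{1\to1}\le CR^{\gamma+1}.
\end{equation}
So it is enough to prove, for $1\le p<2$ and $\eps>0$, that
\begin{equation}\label{lower}
\|(L-z)^{-1}\|_{p\to p}\ge c_\eps R^{D(1/p-1/2)+1/2-C\eps}.
\end{equation}

Put $T=R^{1+\eps}$. Rescaling $y$, which does not change operator norms, we may assume $V=(\varrho/T)^{2\sigma}$. Consider functions $\varrho^{(1-N)/2}g(\varrho,y)$. After Fourier transform in $y$, the operator $L$ acts on $g$ as $-\partial_\varrho^2+q$, where
\[
q=\frac{(N-1)(N-3)}{4\varrho^2}+(\varrho/T)^{2\sigma}|\eta|^2.
\]
We work where $r_0\le\varrho\le2T$ and $|\eta|\le c_0$, with $r_0$ large and $c_0$ small. There $q$ is small, and $|\partial_\varrho^j\partial_\eta^\nu q|\le C\varrho^{-j}$.

Define $k_0=\sqrt{z-q}$ and $k_{j+1}=\sqrt{z-q+i\partial_\varrho k_j}$. By induction, $k_{j+1}-k_j$ satisfies the same bounds as $q$ with an extra factor $\varrho^{-j-1}$. The function $w=\exp(i\int_{r_0}^\varrho k_J)$ solves
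\[
(-\partial_\varrho^2+q-z)w=i\,\partial_\varrho(k_{J-1}-k_J)\,w .
\]
Since $k_J=k_0+i\partial_\varrho k_0/(2k_0)+O(\varrho^{-2})$, we have $w=a\exp(i\int_{r_0}^\varrho k_0)$, where $|a|\simeq1$ and the $\eta$-derivatives of $a$ are bounded. Also $\operatorname{Im}k_0\simeq1/R$. Thus $|\partial_\eta^\nu w|\le C\varrho^{|\nu|}e^{-c\varrho/R}$.

Let $\theta(\varrho)$ be a smooth cutoff supported in $(r_0,2T)$, equal to $1$ on $[2r_0,T]$, with bounded derivatives. Fix $0\ne\phi\in C_c^\infty(\{|\eta|<c_0\})$, and put
\[
g(\varrho,y)=\theta(\varrho)\int\phi(\eta)w(\varrho,\eta)e^{iy\cdot\eta}\,d\eta,\qquad u=\varrho^{(1-N)/2}g .
\]
For $J$ large, integration by parts in $\eta$ gives
\[
|(L-z)u|\le C\varrho^{-N-1}(1+|y|)^{-m-1}.
\]
Here the cutoff at $\varrho\simeq T$ is harmless because of the factor $e^{-cR^\eps}$. Hence $\|(L-z)u\|_p\le C$.

Let $R\le\varrho\le2R$. As a function of $\eta$, the imaginary part of $\int_{r_0}^\varrho k_0$ is bounded together with its derivatives. Its real part is a constant minus $R^{1-2\sigma\eps}\varphi(\eta)$, where $\varphi$ is uniformly smooth and uniformly convex. Stationary phase gives $|g|\le CR^{-(1-2\sigma\eps)m/2}$, whereas $\int|g|^2dy\ge c$ by Plancherel's theorem. Therefore $\int|g|^pdy\ge cR^{(1-2\sigma\eps)m(1-p/2)}$, and
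\[
\|u\|_p^p\ge cR^{1+(D-1)(1-p/2)-C\eps}.
\]
This proves \eqref{lower}. Comparison with \eqref{res1} as $p\downarrow1$, and with \eqref{res2}, completes the proof of Theorem~\ref{thm1}.\qed

\part{Multipliers on contact and fat manifolds}\label{part2}

We now assume the hypotheses of Theorem~\ref{thm2}. Let $n$ and $m$ be the rank and corank of $\mathcal D$, so that $D=n+m$ and $\mathcal Q=n+2m$. For $0\ne X\in\mathcal D_z$, the map $\theta\mapsto\theta([X,\cdot])$ is injective, and its values annihilate $X$. Thus
\begin{equation}\label{rank}
n\ge m+1\ge2.
\end{equation}
Conditions \eqref{D} and \eqref{UE} hold \cite{JS}, and $L$ has unit propagation speed.

Around each $z'$ we use uniformly smooth coordinates $(x,y)\in\R^n\times\R^m$, centred at $z'$, with $\mathcal D_{z'}=\{dy=0\}$. For small $t$, the ball $B(z',t)$ has volume comparable to $t^{\mathcal Q}$ and lies in $\{|x|\le Ct,\ |y|\le Ct^2\}$. We fix an embedding $\iota$ of $M$ in a Euclidean space, and put $\varrho(z)=|\iota(z)-\iota(z')|$.

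For bounded $\lambda$, the left-hand side of \eqref{goal} is at most $C\|F\|_\infty\le CR$. Hence $\lambda$ is assumed large.

\section{Commutator estimates}

Let $\Psi^j$ denote the classical pseudodifferential operators of order $j$. Let $\mathcal P^k$ be the span of the operators $AX_{j_1}\cdots X_{j_l}$ with $A\in\Psi^0$ and $0\le l\le k$. Then $\mathcal P^j\mathcal P^k\subset\mathcal P^{j+k}$ and $L\in\mathcal P^2$.

For $k\in\mathbb Z$, let $\mathcal H^k$ be the space with norm $\|(1+\lambda^{-2}L)^{k/2}u\|$. For $k\ge0$, the Rothschild--Stein estimates \cite{RoS} show that this norm is equivalent, uniformly in $\lambda\ge1$, to the sum of the $\lambda^{-l}\|X_{j_1}\cdots X_{j_l}u\|$ with $l\le k$. Using duality for negative indices, we get
\begin{equation}\label{order}
\|P\|_{\mathcal H^k\to\mathcal H^{k-j}}\le C\lambda^j,\qquad P\in\mathcal P^j,\quad k\in\mathbb Z .
\end{equation}
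We call $B\in\Psi^1$ a \emph{symmetry} if $[B,X_j]\in\mathcal P^1$ for every $j$. In that case $[B,\mathcal P^k]\subset\mathcal P^k$ for all $k$.

\begin{lemma}\label{symmetry}
Every smooth vector field $Y$ can be written as $Y=B+P$, where $B$ is a symmetry and $P\in\mathcal P^1$.
\end{lemma}

\begin{proof}
Let $\xi_Y$ and $\xi_j$ be the linear functions on $T^*M$ defined by $Y$ and $X_j$. Let $\Sigma$ be the annihilator of $\mathcal D$ with the zero section removed. Locally, some $n$ of the $X_j$ form a frame of $\mathcal D$. Fatness says that the corresponding matrix of Poisson brackets $\{\xi_j,\xi_i\}$ is invertible on $\Sigma$.

Hence there are smooth functions $c_j$, homogeneous of degree zero, such that $\{\xi_Y-\sum_jc_j\xi_j,\xi_i\}=0$ on $\Sigma$ for all $i$. This condition is pointwise and affine in $(c_j)$, so the local solutions can be patched. Let $P=\sum_jA_jX_j$, where $A_j\in\Psi^0$ has principal symbol $c_j$. The principal symbol of $[Y-P,X_i]$ vanishes on $\Sigma$. It is therefore a combination of the $\xi_j$ with smooth coefficients of degree zero.
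\end{proof}

\begin{proposition}\label{comm}
Let $F$ be supported in $[0,8]$, with $\|F\|_{C^j}\le C_jR^{j+1}$ for all $j$. For smooth vector fields $Y_1,\dots,Y_l$,
\[
\|\ad_{Y_1}\cdots\ad_{Y_l}F(\lambda^{-2}L)\|\le CR^3(\lambda+R)^l .
\]
The constant is uniform when the $Y_i$ range over a bounded set in $C^\infty$.
\end{proposition}

\begin{proof}
Let $\zeta$ range over a bounded subset of $\mathbb C\setminus\R$. A $j$-fold commutator of $(\lambda^{-2}L-\zeta)^{-1}$ with symmetries is a sum of products of at most $j+1$ resolvents, separated by elements of $\lambda^{-2}\mathcal P^2$. By \eqref{order}, it maps $\mathcal H^k$ to $\mathcal H^{k+2}$ with norm at most $C|\operatorname{Im}\zeta|^{-j-1}$.

Write $F(s)=G(s)(1+s)^{-l}$. The function $G$ has a compactly supported extension $\tilde G$ to $\mathbb C$ with $|\bar\partial\tilde G|\le C\|G\|_{C^{j+2}}|\operatorname{Im}\zeta|^{j+1}$. We use the Helffer--Sj\"ostrand formula
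\[
G(\lambda^{-2}L)=\frac1\pi\int_{\mathbb C}\bar\partial\tilde G(\zeta)(\lambda^{-2}L-\zeta)^{-1}\,dA(\zeta).
\]
Together with the Leibniz rule, it shows that any $j$-fold commutator $T_j$ of $F(\lambda^{-2}L)$ with symmetries maps $\mathcal H^{-l}$ to $\mathcal H^l$ with norm at most $CR^{j+3}$.

By Lemma~\ref{symmetry}, the operator in the statement is a finite sum of terms $P'T_jP''$, with $P'\in\mathcal P^{k'}$, $P''\in\mathcal P^{k''}$ and $k'+j+k''\le l$. Each has norm at most $C\lambda^{k'+k''}R^{j+3}$. The decomposition in Lemma~\ref{symmetry} is linear and continuous in $Y$, which gives the uniformity.
\end{proof}

\section{Estimates for packets}

Let $\lambda\le\mu\le\lambda^2$. A \emph{$\mu$-packet} is a real smooth function $v$, supported in $\{\varrho\le C/\lambda\}$, such that $\|\partial^\nu v\|\le C_\nu\mu^{|\nu|}$ for all multi-indices $\nu$. It has \emph{order $l$} if $v=\sum_{|\nu|=l}\mu^{-l}\partial^\nu v_\nu$ with $\mu$-packets $v_\nu$. All constants in these definitions are independent of $\lambda$, $\mu$, $R$ and $z'$.

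\begin{lemma}\label{localize}
If $F$ is an $R$-bump and $v$ is a $\mu$-packet of order $l$, then
\[
\|\varrho^lF(\lambda^{-2}L)v\|\le C_lR^3\Bigl(\frac{\lambda+R}\mu\Bigr)^l .
\]
\end{lemma}

\begin{proof}
Put $\Lambda=\lambda+R$. Let $\mathcal O$ be the class of families of operators $A$ which satisfy all the bounds in Proposition~\ref{comm}. It is stable under multiplication by smooth functions and under $\Lambda^{-1}\ad_Y$. For a smooth function $h$, the identity
\[
[h,A]Y=[hY,A]-h[Y,A]
\]
shows that $\Lambda^{-1}[h,A]Y\in\mathcal O$ whenever $A\in\mathcal O$.

Fix a cutoff supported in the chart and equal to $1$ near $z'$, and use it to extend the fields $\partial_i$ to $M$. Let $h$ be either a coordinate function times this cutoff, or one minus the cutoff. If $v$ has order $l\ge1$, then $v=\mu^{-1}\sum_i\partial_iv_i$ with $v_i$ of order $l-1$. The function $\lambda hv$ is also a packet of order $l-1$, because $h$ is linear and $O(1/\lambda)$ on the supports, and $\lambda\le\mu$. Now
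\[
hAv=\frac\Lambda\mu\sum_i\bigl(\Lambda^{-1}[h,A]\partial_i\bigr)v_i+\frac1\lambda A(\lambda hv),
\]
and $1/\lambda\le\Lambda/\mu$. Iterating $l$ times gives $\|h^lAv\|\le CR^3(\Lambda/\mu)^l$. Since $\varrho^l\le C\sum_h|h|^l$, the lemma follows.
\end{proof}

The next lemma plays the part of Proposition~\ref{average}.

\begin{lemma}\label{cluster}
Let $v$ be a $\mu$-packet, and put $\vartheta=\mu/\lambda^2$. For every interval $I\subset[1/4,4]$ of length at most $\vartheta$, and every $0<\eps<1$,
\[
\|\mathbf1_I(\lambda^{-2}L)v\|^2\le C_\eps\vartheta^{1-\eps}.
\]
\end{lemma}

\begin{proof}
We may assume that $\vartheta$ is small. Fix $a\in I$. Let $0\le G\le1$ equal $1$ on $I$, be supported in $[a-2\vartheta,a+2\vartheta]$, and satisfy $|G^{(j)}|\le C_j\vartheta^{-j}$. Put $w=G(\lambda^{-2}L)v$ and $f=(L-a\lambda^2)w$. It suffices to estimate $\|w\|$, and we may assume $\|w\|\ge\vartheta$.

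Since $\vartheta^{-1}\le\lambda\le\mu$, Proposition~\ref{comm} gives $\|w\|_{H^j(M)}\le C_j\vartheta^{-3}\mu^j$ for all $j$. Interpolating with $L^2$ for large $j$, we obtain
\begin{equation}\label{wbounds}
\|w\|_{H^1(M)}\le C_\eps\vartheta^{-\eps}\mu\|w\|,\qquad\|f\|\le2\mu\|w\|,\qquad\|\nabla_Lw\|\le C\lambda\|w\|.
\end{equation}

Let $\ell=K/\lambda$, with a large constant $K$, and set
\[
\varphi=(\ell^2+\varrho^2)^{1/2},\qquad g=\ell^2\varphi^{-3},\qquad Z=\sum_j(X_j\varphi)X_j .
\]
Derivatives of $\varphi$ of order $j$ are $O(\varphi^{1-j})$. Hence
\[
|\dv Z|\le C/\ell,\qquad|L(\dv Z)|+|Lg|\le C\ell^{-2}g .
\]
In the ambient Euclidean space, the Hessian of $\varphi$ is at least $g$ times the identity. Moreover, $[X_i,Z]=\sum_j(X_iX_j\varphi)X_j+\sum_j(X_j\varphi)[X_i,X_j]$. Consequently
\[
\sum_iX_iw\,[X_i,Z]w\ge cg|\nabla_Lw|^2-C|\nabla_Lw||dw|.
\]
Thus \eqref{Rellich} gives
\[
\int g|\nabla_Lw|^2\le C\ell^{-2}\int gw^2+C\lambda\|w\|\bigl(\|f\|+\|w\|_{H^1(M)}\bigr).
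\]
On the other hand, \eqref{weight} gives
\[
a\lambda^2\int gw^2\le\int g|\nabla_Lw|^2+C\ell^{-2}\int gw^2+\ell^{-1}\|f\|\|w\|.
\]
For $K$ large, the terms with $\ell^{-2}$ are absorbed. Since $g\ge c\lambda$ on the support of $v$, \eqref{wbounds} yields $\|w\|_{\operatorname{supp}v}^2\le C\vartheta^{1-\eps}\|w\|^2$. Finally, $\|w\|^2\le\langle w,v\rangle\le C\vartheta^{(1-\eps)/2}\|w\|$.
\end{proof}

\section{Proof of Theorem~\ref{thm2}}

Choose an even Schwartz function $\Phi$, positive on $[1/2,2]$, whose Fourier transform is supported in $[-1,1]$. Put $u=\Phi(\sqrt L/\lambda)\delta_{z'}$. Division by $\Phi(\sqrt{\cdot})$ preserves $R$-bumps. So, to prove \eqref{goal}, we may estimate $F(\lambda^{-2}L)u$ on $B(z',t)$, where $t=R/\lambda$.

The function $u$ is supported in $B(z',1/\lambda)$, and $|u|\le C\lambda^{\mathcal Q}$ by \eqref{UE}. Every vector field belongs to $\mathcal P^2$. Hence \eqref{order} shows that $\lambda^{-\mathcal Q/2}u$ is a $\lambda^2$-packet.

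Fix $\eps>0$, and choose an integer $l$ with $\eps l\ge3+\mathcal Q/2$. Take a real $\phi\in C_c^\infty(\R^D)$ with integral $1$ and vanishing moments of orders $1,\dots,l$. Put $\phi_\mu=\mu^D\phi(\mu\,\cdot)$. Let $\mu_*=2^{-J}\lambda^2$, where $2^J\le\min\{\lambda,R\}<2^{J+1}$. With convolution in the chart and $\mu\in2^{\mathbb Z}\lambda^2$,
\[
u=\phi_{\mu_*}*u+\sum_{\mu_*<\mu\le\lambda^2}(\phi_\mu-\phi_{\mu/2})*u+(u-\phi_{\lambda^2}*u).
\]
For any fixed $\psi\in C_c^\infty(\R^D)$, the size and support of $u$ give $\|\psi_\mu*u\|_1\le C$ and $\|\psi_\mu*u\|_\infty\le C\lambda^n\mu^m$. Each of the $O(\log R)$ terms above therefore has the form
\[
(\lambda^n\mu^m)^{1/2}v,\qquad\mu_*\le\mu\le\lambda^2,
\]
with a $\mu$-packet $v$. All these packets except the first have order $l$. For the middle terms this follows from the vanishing moments, and for the last term from Taylor's formula.

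For such a term, let
\[
S=B(z',t)\cap\{\varrho\le CR^\eps(\lambda+R)/\mu\}.
\]
For the first term, $S=B(z',t)$ if $C$ is large. For the others, $\lambda^n\mu^m|B(z',t)|\le CR^{\mathcal Q}$. By Lemma~\ref{localize}, their contribution to the integral over $B(z',t)\setminus S$ is at most $CR^{\mathcal Q/2+3-\eps l}\le C$.

It remains to integrate over $S$. Divide $[1/4,4]$ into intervals $I$ of length between $\vartheta/2$ and $\vartheta=\mu/\lambda^2$. Since $\vartheta^{-1}\le R$,
\[
\sum_I\sup_I|F|^2\le C\bigl(\vartheta^{-1}\|F\|_2^2+\|F\|_2\|F'\|_2\bigr)\le CR.
\]
Lemma~\ref{cluster} gives $\|F(\lambda^{-2}L)v\|^2\le CR^{1+\eps}\mu/\lambda^2$. By Cauchy--Schwarz, the square of the contribution of $S$ is at most $CR^\eps\Gamma$, where
\[
\Gamma=R\lambda^{n-2}\mu^{m+1}|S|.
\]

\textit{Case 1: $R\le\lambda$.} Here $|S|\le CR^{n\eps}(\lambda/\mu)^nt^{2m}$ and $\mu\ge\lambda^2/R$. By \eqref{rank},
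\[
\Gamma\le CR^{D+n\eps}\Bigl(\frac{R\mu}{\lambda^2}\Bigr)^{m+1-n}\le CR^{D+n\eps}.
\]

\textit{Case 2: $R>\lambda$.} Here $|S|\le CR^{D\eps}\min\{1,R/\mu\}^D\le CR^{D\eps}(R/\mu)^{m+1}$. Since $n\ge2$,
\[
\Gamma\le C\lambda^{n-2}R^{m+2+D\eps}\le CR^{D+D\eps}.
\]
Summing the $O(\log R)$ terms proves \eqref{goal}. Theorem~\ref{thm2} follows from Proposition~\ref{reduce}.\qed

\part{Surfaces with a large critical order}\label{part3}

We show that a sufficiently accurate quasimode cannot stay near the singular point. The large spectral density at that point is then visible in the elliptic region.

\section{Proof of Theorem~\ref{thm3}}

Near $o$, write $X_1=\partial_x$, $X_2=x^k\partial_y$ and $X_3=y\partial_y$. Then $|B(o,r)|\simeq r^{\mathcal Q}$ for small $r$, with $\mathcal Q=k+2$. By \cite{JS}, $e^{-tL}(o,o)\simeq t^{-\mathcal Q/2}$ as $t\to0$. Consequently $\|\mathbf1_{[1,2]}(\lambda^{-2}L)\delta_o\|^2\ge c\lambda^{\mathcal Q}$ along a sequence $\lambda\to\infty$.

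For such $\lambda$, put $R=\lambda\log^2\lambda$. By the pigeonhole principle, there are $a\in[1,2]$ and a function $F=\phi(R(\cdot-a))$, with a fixed real $\phi\in C_c^\infty(\R)$, such that $w=F(\lambda^{-2}L)\delta_o$ satisfies
\begin{equation}\label{mass}
\|w\|^2\ge c\lambda^{\mathcal Q}/R .
\end{equation}
Set $f=(L-a\lambda^2)w$. Then $\|f\|\le C\lambda(\log\lambda)^{-2}\|w\|$ and $\|\nabla_Lw\|\simeq\lambda\|w\|$. Since $k!\,\partial_y$ is a commutator of length $k+1$, \cite{RoS} gives $\|\partial_yw\|\le C\lambda^{k+1}\|w\|$ near $o$.

Let $K$ and $C_1$ be large constants, and set
\begin{gather*}
\tau=(K/\lambda)^{k+1},\qquad\ell=C_1\log\lambda,\qquad g=\log(y^2+x^{2k+2}+\tau^2),\\
Z_0=\ell\bigl(x\partial_x+(k+1)y\partial_y\bigr)+g\,y\partial_y .
\end{gather*}
A computation gives
\[
[X_1,Z_0]=\ell X_1+g_xX_3,\quad[X_2,Z_0]=(\ell+g+yg_y)X_2,\quad[X_3,Z_0]=yg_yX_3 .
\]
We have $|yg_x|\le(k+1)|x|^k$, $yg_y\ge0$ and $y^3g_y\ge y^2-x^{2k+2}-\tau^2$. For $C_1$ large it follows that, near $o$,
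\[
\sum_jX_jw\,[X_j,Z_0]w\ge|\nabla_Lw|^2-\tau^2|\partial_yw|^2 .
\]
Moreover, $|Z_0w|\le C\ell|\nabla_Lw|$, and $\dv Z_0=(k+2)\ell+g+yg_y=O(\ell)$. Homogeneity in $(x,y,\tau)$, with weights $(1,k+1,k+1)$, shows that $|L(\dv Z_0)|\le C\lambda^2/K^2$, with $C$ independent of $K$.

Let $0\le\chi\le1$ be a cutoff supported in the chart and equal to $1$ near $o$, and let $\Omega=\operatorname{supp}(1-\chi)$. Applying \eqref{Rellich} with $Z=\chi Z_0$, we obtain
\begin{align*}
\|\nabla_Lw\|^2\le{}&C\ell\bigl(\lambda\|f\|\|w\|+\|\nabla_Lw\|_\Omega^2+\|w\|^2\bigr)\\
&+C\bigl(\lambda^2K^{-2}+K^{2k+2}\bigr)\|w\|^2 .
\end{align*}
Take first $K$ and then $\lambda$ large. This gives $\lambda^2\|w\|^2\le C\ell\|\nabla_Lw\|_\Omega^2$.

Let $0\le\psi\le1$ be smooth, equal to $1$ on $\Omega$ and zero near $o$. Pairing $Lw$ with $\psi^2w$ gives $\|\nabla_Lw\|_\Omega^2\le C\lambda^2\|w\|\|\psi w\|$. Hence $\|\psi w\|\ge c\|w\|/\ell$. Since $L$ is elliptic on the support of $\psi$, Nash's inequality in dimension two gives
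\[
\|\psi w\|^2\le C\|\psi w\|_1\|\psi w\|_{H^1}\le C\lambda\|w\|_1\|w\|.
\]
Together with \eqref{mass}, this yields $\|w\|_1\ge c\lambda^{(k-1)/2}(\log\lambda)^{-3}$.

Finally, $w=F(\lambda^{-2}L)u$, where $u=\theta(\lambda^{-2}L)\delta_o$ and $\theta\in C_c^\infty(0,4)$ equals $1$ on $[1/2,3]$. By \eqref{W}, $\|u\|_p\le C\lambda^{\mathcal Q(1-1/p)}$ for $1<p<2$. If \eqref{MH} holds, then
\[
\|w\|_1\le C\|w\|_p\le C_pR^{s-1/2}\lambda^{\mathcal Q(1-1/p)}.
\]
Letting $\lambda\to\infty$ and then $p\downarrow1$, we conclude that $s\ge k/2$.\qed

\end{document}
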